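\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ee}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[The excess of the planar Coulomb gas]{The planar Coulomb gas has excess $\max(1,\lfloor 2/\sqrt\beta\rfloor)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how many particles can be deleted from an infinite two-dimensional Coulomb gas before it ceases to be a uniqueness set for the Bargmann--Fock space. For every inverse temperature $\beta>0$ and every bulk limit of the gas, this number is almost surely $\max(1,\lfloor 2/\sqrt\beta\rfloor)$. We also find it in all the Fock spaces $\FF^p$, $0<p\le\infty$, critical cases included.
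\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Formulation of the main result}
For $0<p\le\infty$, the Fock space $\FF^p$ consists of the entire functions $f$ such that $f(z)e^{-|z|^2/2}\in L_p(\CC)$. These spaces increase with $p$. The reproducing kernels of the Bargmann--Fock space $\FF^2$ are the coherent states $z\mapsto e^{z\bar x}$. A discrete set has \emph{excess} $k$ in $\FF^p$ if it is a uniqueness set for $\FF^p$ after the deletion of any $k$ points, but not after the deletion of $k+1$ points. Perelomov \cite{Per} showed that a lattice of the critical density $1/\pi$ has excess one in $\FF^2$. We compute the excess when the lattice is replaced by a Coulomb gas of the same density.

Fix $\beta>0$ and a real function $V\in C^2(\CC)$ such that $\Delta V$ is bounded above and $\liminf_{\zeta\to\infty}V(\zeta)/\log|\zeta|>1$. For large $N$, the Coulomb gas is the probability measure on $\CC^N$ with density proportional to
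\begin{equation}\label{gas}
\prod_{i<j}|\zeta_i-\zeta_j|^\beta\prod_{i}e^{-\beta NV(\zeta_i)}.
\end{equation}
Let $\zeta_0$ be an interior point of the support of the equilibrium measure of $V$, with $\Delta V(\zeta_0)>0$. Rescale the particles to density $1/\pi$ by setting
\begin{equation}\label{rescale}
z_i=(\zeta_i-\zeta_0)/\delta(N),\qquad \delta(N)=(N\Delta V(\zeta_0)/2)^{-1/2}.
\end{equation}
A \emph{bulk limit} is a subsequential limit in law of the point processes $\{z_i\}$. Bulk limits exist, see \cite{AS} or Subsection \ref{sub-limit}. We do not assume that they are unique, stationary or ergodic. For $V=|\zeta|^2/2$ the gas is the one-component plasma. It is the Ginibre ensemble if $\beta=2$, and the distribution of particles in the Laughlin state at filling $1/m$ if $\beta=2m$. Set
$$
\kappa(p)=\begin{cases}\dfrac2p+\dfrac p{2\beta},& 0<p\le2\sqrt\beta,\\[2mm]
\dfrac2{\sqrt\beta},&2\sqrt\beta\le p\le\infty.\end{cases}
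$$

\begin{theorem}\label{mainthm}
Let $\beta>0$ and let $X$ be a bulk limit. Almost surely, for all $p\in(0,\infty]$ and all finite sets $S\subset X$,
$$
\dim\{f\in\FF^p: f=0\text{ on }X\setminus S\}=\max\bigl(0,\#S-\lfloor\kappa(p)\rfloor\bigr).
$$
In particular, $X$ has excess $\lfloor\kappa(p)\rfloor$ in $\FF^p$.
\end{theorem}

\begin{corollary}
Almost surely, the coherent states $e^{z\bar x}$, $x\in X\setminus S$, form a complete and minimal system in $\FF^2$ for every set $S\subset X$ of cardinality $\max(1,\lfloor2/\sqrt\beta\rfloor)$.
\end{corollary}

Thus Perelomov's theorem holds for the gas exactly when $\beta>1$. As $\beta$ decreases, the excess jumps to $k$ at $\beta=4/k^2$, $k=2,3,\dots$. Taking for $S$ the particles in a large disc, one reads off their number from the particles outside it. This gives another proof of number rigidity, which Lebl\'e \cite{Leb} established for the one-component plasma.

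For the Ginibre process, Ghosh \cite{Gh} proved completeness, and Bufetov \cite{Buf} noted that the excess is at most $3$. Both arguments are determinantal. For $\beta\ne2$ we know of no earlier proof that $X$ is a uniqueness set, or that its excess is finite.

On the line, Bufetov \cite{Buf} showed that the sine-process has Paley--Wiener excess one, by reducing the question to the large values of a logarithmically correlated field. We use a reduction of the same kind. Bourgade, Sodin and Zeitouni \cite{BSZ} found the excess of $\mathrm{Sine}_\beta$ for all $\beta$. The closest planar result is due to Borichev and Sodin \cite{BS}. They found the excess in the Bargmann--Fock space of the critical lattice perturbed by independent Gaussian variables of variance $b^2$, and stated the formula for other $p$. Their answer agrees with ours when, in their normalization, $\pi b^2=1/\beta$. In their model the large scales of the field are an explicit Gaussian series. In the Coulomb gas nothing is independent, and most of our work goes into producing the Gaussian field.

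The proof uses an entire function whose zeros are the particles. We first fix notation. Let $B(x,r)$ be the closed disc, $dA$ the area measure, and $\jb z=1+|z|$. Let $\varphi$ be a smooth radial function of integral one, positive in the open unit disc and zero outside it. Write
$$
\varphi_r=r^{-2}\varphi(\cdot/r),\qquad f_r=f*\varphi_r,\qquad \lambda=\log|\cdot|*\varphi .
$$
The function $\lambda$ is smooth, $\lambda(z)=\log\jb z+O(1)$, and $\lambda(z)\ge\log|z|$ with equality for $|z|\ge1$. Constants $c,C>0$ may depend on $\beta,V,\zeta_0,p$ and on fixed cutoff functions.

\begin{proposition}\label{prop-G}
Every bulk limit $X$ can be realized as the zero set of a random entire function $G$ with simple zeros, such that the function
$$
U(z)=\log|G(z)|-|z|^2/2
$$
satisfies $U_1(0)=0$ and the following holds.
\begin{enumerate}
\item Set $\Omega(x,r)=1+\sup_{y\in B(x,r)}\int_{B(y,1)}|U-U_1(x)|\,dA$. For each $s>0$ there is $C(s)$ such that
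\begin{equation}\label{osc-moment}
\ee e^{s\Omega(x,r)}\le(2+r)^{C(s)},\qquad x\in\CC,\ r\ge0.
\end{equation}
\item For a disc $D=B(0,r)$, write $G=c\,G_D\prod_{i=1}^n(z-z_i)$, where $z_1,\dots,z_n$ are the zeros in $D$ and $G_D(0)=1$. For all but countably many $r$, conditionally on $n$ and $G_D$, these zeros have density on $D^n$ proportional to $e^{-\beta H}$, where
$$
H=-\sum_{i<j}\log|z_i-z_j|-\sum_i\Bigl(\log|G_D(z_i)|-\frac{|z_i|^2}2\Bigr).
$$
\end{enumerate}
\end{proposition}

Theorem \ref{mainthm} is derived in Subsection \ref{sub-derive} from

\begin{lemma}\label{main-lemma}
Fix $p\in(0,\infty]$. Almost surely, for real $a$, we have $\jb z^{-a}e^{U}\in L_p(\CC)$ if and only if $a>\kappa(p)$.
\end{lemma}

For the finite gas, the leading order of the maximum of the potential over a macroscopic region was found by Lambert, Lebl\'e and Zeitouni \cite{LLZ} and by Peilen \cite{Pei}. Lemma \ref{main-lemma} concerns the other order of limits, in which $N\to\infty$ first. Its endpoint $a=\kappa(p)$ also requires more than the leading order.

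\subsection{Outline of the argument}
There are three steps. They do not use local laws or expansions of the free energy.

In Section \ref{sec-G} we prove \eqref{osc-moment}. The potential is superharmonic away from the particles, so if it is very low somewhere, then it is low at a particle. Moving this particle to a place where the potential is high releases much energy and changes the oscillation only a little. This bounds each exponential moment of the oscillation by a lower one. Moving one particle at a time is the Lagrange polynomial method of Ameur \cite{Am} and Ameur--Romero \cite{AR}. For maximum principles in Coulomb gases see Thoma \cite{Th}.

In Section \ref{sec-ward} we turn the Ward identity, cf.\ Johansson \cite{Joh} and Ameur--Hedenmalm--Makarov \cite{AHM}, into an approximate Gaussian integration by parts formula. The obstacle is the anisotropy term, which Lebl\'e--Serfaty \cite{LS} and Bauerschmidt--Bourgade--Nikula--Yau \cite{BBNY} control by expanding the free energy. We instead slide the particles inside an ellipse along concentric ellipses. This motion preserves area and has constant nonzero strain. If the anisotropy were large, one of the two directions of sliding would substantially lower the energy, which is unlikely under a Gibbs measure.

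In Section \ref{sec-concl} we compare $U$ with the Gaussian free field, simultaneously at all points of $B(0,4R)$ and all scales between $(\log R)^{60}$ and $R$. The comparison is by Stein's method, as in Lambert--Ledoux--Webb \cite{LLW}, applied to smoothed maxima, as in Chatterjee \cite{Ch}. The endpoint $a=\kappa(p)$ is decided by the fluctuations of $U_R(0)$; the corresponding term plays the same role in \cite{BS}.

\subsection{Further directions}
We do not know whether the complete and minimal systems found here are hereditarily complete for every $\beta$. It would also be interesting to find the excess for local limits at the boundary of the droplet, where the Fock space has to be replaced by a smaller space.

\section{The random entire function of the gas}\label{sec-G}

\subsection{The finite gas}
We use the following facts \cite[Theorem I.1.3]{ST}, \cite{HM}. The equilibrium measure $\sigma$ is a compactly supported probability measure, with density $\Delta V/2\pi$ on its support. For a suitable constant, $h=\log|\cdot|*\sigma+\mathrm{const}$ satisfies $h\le V$, with equality on the support of $\sigma$. Set
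$$
Q_N(z)=NV(\zeta_0+\delta(N)z),\qquad h_N(z)=Nh(\zeta_0+\delta(N)z).
$$
Then $h_N\le Q_N$, $\Delta Q_N\le C$ and $0\le\Delta h_N\le C$. On any fixed disc, $h_N=Q_N$ and $\Delta h_N\ge1$ for large $N$. By Taylor's formula there are complex quadratic polynomials $q_N$ such that
\begin{equation}\label{taylor}
Q_N(z)-|z|^2/2-\re q_N(z)\to0\quad\text{locally uniformly}.
\end{equation}
For the rescaled configuration $Z=(z_1,\dots,z_N)$, put
$$
u=\sum_i\log|\cdot-z_i|-Q_N,\qquad \tilde u=\sum_i\log|\cdot-z_i|-h_N .
$$
Thus $u\le\tilde u$, and $\tilde u$ is bounded near infinity. A superscript $j$ means that the term $i=j$ is omitted. Let $\pi_N$ be the density of $Z$, and let $Z^{j,w}$ be $Z$ with $z_j$ replaced by $w$. Then
\begin{equation}\label{ratio}
\pi_N(Z^{j,w})/\pi_N(Z)=\exp\beta\bigl(u^j(w)-u^j(z_j)\bigr).
\end{equation}

\subsection{Exponential moments of the oscillation}
\begin{lemma}\label{lem-osc}
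For each $s_0>0$ there is $C(s_0)$ such that, for all $x\in\CC$ and $r\ge0$,
$$
\limsup_{N\to\infty}\ee\exp\bigl(s_0\osc_{B(x,r)}u_1\bigr)\le(2+r)^{C(s_0)}.
$$
\end{lemma}

\begin{proof}
We take $x=0$. For another centre, only the threshold for $N$ changes. We may assume that $s_0$ is a multiple of $\beta/2$. Choose $K$ with $\beta(K-1)\ge2s_0+3$. Put $g=K\lambda(\cdot/K')$, with $K'$ so large that $3\Delta g\le1$. The function $g$ is Lipschitz, $\Delta g$ has compact support, and $g=K\log\jb z+O(1)$. Hence $3\Delta g\le\Delta h_N$ for large $N$. Constants in this proof may depend on $K$, but not on $N$ or $Z$. Define
$$
M=\max_{\CC}(u_1-g),\qquad m=\min_{\CC}(\tilde u_1+3g),\qquad\Theta(Z)=M-m .
$$
For large $N$ we have $\osc_{B(0,r)}u_1\le\Theta+4K\log\jb r+C$. So it suffices to prove $\ee e^{s_0\Theta}\le C$.

\smallskip
\emph{Step 1: there is a particle $z_j$ with}
\begin{equation}\label{low-particle}
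u^j(z_j)\le\tfrac12(M+m)-g(z_j)+C.
\end{equation}
Let $\delta_i=\frac14\min(1,\min_{k\ne i}|z_k-z_i|)$. The discs $B(z_i,\delta_i)$ are disjoint. The function
$$
W=\tilde u+3g+\sum_i\log^+\frac{\delta_i}{|\cdot-z_i|}
$$
is continuous, tends to $+\infty$ at infinity, and is superharmonic off the circles $\partial B(z_i,\delta_i)$. It therefore attains its minimum $m'$ at a point $z_*$ of one of these circles, say the $j$-th. By disjointness, the last sum has integral at most $C$ over any unit disc. Since $m'\le\min W_1$, it follows that $m'\le m+C$.

On $B(z_j,3\delta_j)$ we have $W=\log\max(|\cdot-z_j|,\delta_j)+Y$, where $Y=\tilde u^j+3g$ and $|\Delta Y|\le C$. On this disc $Y\ge m'-\log(3\delta_j)$, while $Y(z_*)=m'-\log\delta_j$. Since $Y$ differs there from a harmonic function by $O(1)$, Harnack's inequality gives $Y(z_j)\le m'-\log\delta_j+C$. Hence
\begin{equation}\label{low1}
u^j(z_j)\le m-3g(z_j)-\log\delta_j+C.
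\end{equation}
On the other hand, $\log|z_j-z_i|\le\lambda(z_j-z_i)$ for all $i\ne j$. For the nearest neighbour of $z_j$ one may add $\log\delta_j+C$ to the right-hand side. Also $Q_N*\varphi\le Q_N+C$. Hence
\begin{equation}\label{low2}
u^j(z_j)\le u_1(z_j)+\log\delta_j+C\le M+g(z_j)+\log\delta_j+C.
\end{equation}
Averaging \eqref{low1} and \eqref{low2} gives \eqref{low-particle}.

\smallskip
\emph{Step 2: moving this particle.} Let $w_*$ be a maximum point of $u_1-g$. By Jensen's inequality,
$$
\int_{B(w_*,1)}e^{\beta u^j}dA\ge c\exp\beta\bigl(M+g(w_*)-\lambda(w_*-z_j)\bigr).
$$
With \eqref{ratio} and \eqref{low-particle}, this gives
\begin{equation}\label{gain}
\int_{B(w_*,1)}\frac{\pi_N(Z^{j,w})}{\pi_N(Z)}\,dA(w)\ge c\,e^{\beta\Theta(Z)/2}\bigl(\jb{w_*}\jb{z_j}\bigr)^{\beta(K-1)}.
\end{equation}
The move changes $u_1$ and $\tilde u_1$ by $\lambda(\cdot-w)-\lambda(\cdot-z_j)$, so
\begin{equation}\label{loss}
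\Theta(Z)\le\Theta(Z^{j,w})+2\log\bigl(\jb w\jb{z_j}\bigr)+C.
\end{equation}
Moreover, there are few particles near $w_*$. Indeed, the mean of $u_1$ over $\partial B(w_*,4)$ exceeds $u_1(w_*)$ by at most $C$, by maximality. By Jensen's formula, it exceeds $u_1(w_*)$ by at least $\log(4/3)\,\#(Z\cap B(w_*,2))-C$. So for $w\in B(w_*,1)$, the configuration $Z^{j,w}$ has at most $C_1$ particles in $B(w,1)$, where $C_1$ is a constant.

\smallskip
\emph{Step 3: induction.} Let $J_j(Z)$ be the indicator of the event that $\#(Z\cap B(z_j,1))\le C_1$. For $0\le s\le s_0$, \eqref{gain}, \eqref{loss} and the choice of $K$ give
$$
e^{(s+\beta/2)\Theta(Z)}\pi_N(Z)\le C\sum_{j=1}^N\int_\CC\frac{(J_je^{s\Theta}\pi_N)(Z^{j,w})}{\jb w^3\jb{z_j}^3}\,dA(w).
$$
Integrate in $Z$, and interchange the variables $z_j$ and $w$ in the $j$-th term:
$$
\ee e^{(s+\beta/2)\Theta}\le C\,\ee\Bigl[e^{s\Theta}\sum_jJ_j\jb{z_j}^{-3}\Bigr].
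$$
A square of side $1/2$ contains at most $C_1$ particles with $J_j=1$, so the sum is bounded by a constant. Thus $\ee e^{(s+\beta/2)\Theta}\le C\,\ee e^{s\Theta}$. Iterating from $s=0$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop-G}}\label{sub-limit}
Let $G_N=c_Ne^{-q_N}\prod_i(z-z_i)$. Choose the random constant $c_N>0$ so that the $\varphi$-average of $\log|G_N|-|z|^2/2$ at the origin vanishes. By \eqref{taylor}, this function differs from $u$ by a constant and a deterministic term that tends to zero locally uniformly.

Since $\log|G_N|\le\log|G_N|*\varphi$, Lemma \ref{lem-osc} and Montel's theorem show that the laws of $G_N$ are tight for locally uniform convergence. Pass to a further subsequence and to a coupling in which $G_N\to G$ almost surely. We have $G\not\equiv0$, because $\max_{B(0,1)}|G_N|\ge1$. Hence the zeros converge, with multiplicities, and $\log|G_N|\to\log|G|$ in $L_{1,\mathrm{loc}}$. So the zero process of $G$ has the law of $X$, and $U_1(0)=0$.

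By Fatou's lemma, $\osc_{B(x,r)}U_1$ satisfies the bound of Lemma \ref{lem-osc}. Since $\Delta U\ge-2$, we have
\begin{equation}\label{submean}
U\le U_1+C.
\end{equation}
The function $\max_{B(x,r+3)}U_1+C-U$ is thus nonnegative on $B(x,r+3)$. Its $\varphi$-averages at points of $B(x,r+2)$ are at most $\osc_{B(x,r+3)}U_1+C$. As $\varphi\ge c$ on $B(0,1/2)$, we get $\Omega(x,r)\le C(1+\osc_{B(x,r+3)}U_1)$. This proves (1).

For all but countably many $r$, almost surely $G$ has no zero on $\partial D$. Then the number of zeros of $G_N$ in $D$, these zeros, and $(G_N)_D$ all converge. Condition the finite gas on the particles outside $D$, which determine $n$ and $(G_N)_D$. By \eqref{taylor}, the conditional density of the particles in $D$ is proportional to $e^{-\beta H+no(1)}$, where $H$ is formed with $(G_N)_D$. Almost surely, these conditional densities converge uniformly to the one stated in (2). Testing against bounded continuous functions of the zeros and of $G_D$ proves (2). In particular, the zeros are simple. \qed

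\subsection{Derivation of Theorem \ref{mainthm} from Lemma \ref{main-lemma}}\label{sub-derive}
The argument is the usual one for Perelomov's theorem, cf.\ \cite{BS}. By \eqref{osc-moment} and the Borel--Cantelli lemma along dyadic radii, almost surely $U_1(z)=O(\log|z|)$ as $z\to\infty$.

Let $P_S=\prod_{x\in S}(z-x)$, and let $f\in\FF^p$ vanish on $X\setminus S$. The function $q=fP_S/G$ is entire. Since $f\in\FF^\infty$,
$$
\log|q(z)|\le(\log|q|*\varphi)(z)\le\#S\cdot\log\jb z-U_1(z)+O(1).
$$
So $q$ is a polynomial. For a nonzero polynomial $q$, the function $qG/P_S$ lies in $\FF^p$ if and only if $\jb z^{\deg q-\#S}e^U\in L_p$. By Lemma \ref{main-lemma}, this means $\deg q\le\#S-\lfloor\kappa(p)\rfloor-1$. This proves the theorem for each fixed $p$.

It remains to treat all $p$ at once. For an integer $k$, the property $\jb z^{-k}e^U\in L_p$ is preserved when $p$ increases, since it says that a fixed entire function lies in $\FF^p$. The set $\{p:\kappa(p)\ge k\}$ is an interval $(0,p_k]$, with $p_k\le\infty$. So it is enough to apply Lemma \ref{main-lemma} to the rational $p$ and to the countably many $p_k$. \qed

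\section{Elliptic rotations and the Ward identity}\label{sec-ward}

\subsection{Notation and the main estimate}
Let $R$ be large, and set
$$
\tau=\log R,\quad\rho=\tau^{30},\quad r_0=\rho^2,\quad b=\rho^{3/5},\quad\ell=\rho^{1/10},\quad t_0=\rho^{-1/5}.
$$
Constants do not depend on $R$. Identify $X$ with its counting measure, and put
$$
\nu=X-dA/\pi=\Delta U/2\pi .
$$
We write $\iint'$ for a double integral with the diagonal removed. Let $r_0\le r\le R^2$. A smooth real function $\xi$ is \emph{admissible of scale $r$} if it is supported in a disc $B(x,r)$ with $|x|\le4R$, and $|\partial^\alpha\xi|\le r^{-|\alpha|}$ for $|\alpha|\le6$.

\begin{proposition}\label{prop-ward}
There is a random variable $L\ge\tau$, with $\ee L^k\le C(k)\tau^k$ for all $k\ge1$, that has the following property. For each admissible $\xi$ there is a random variable $\mathcal E(\xi)$ with $|\mathcal E(\xi)|\le CL^3\rho^{-1/5}$ and
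\begin{equation}\label{ward}
\ee[\nu(\xi)F(Y)]=\frac1{2\beta}\sum_l\ee\bigl[X(\nabla\xi\cdot\nabla\xi_l)\,\partial_lF(Y)\bigr]+\ee[\mathcal E(\xi)F(Y)].
\end{equation}
Here $Y=(\nu(\xi_1),\dots,\nu(\xi_n))$ for arbitrary real $\xi_l\in C_c^\infty(\CC)$, and $F$ is any bounded $C^1$ function with bounded gradient.
\end{proposition}

The rest of this section proves the proposition.

\subsection{Deterministic estimates}
Put $L_0=\tau+\Omega(0,5R^2)$. By \eqref{osc-moment}, $\ee L_0^k\le C(k)\tau^k$. All discs and supports in this subsection are assumed to lie in $B(0,4R^2)$.

For a function of one or two complex variables, let a star denote its maximal modulus over the unit disc or bidisc about a given point. Integrate by parts, and cover the support by unit discs. For smooth compactly supported $f(z)$ and $k(z,w)$ this gives
\begin{equation}\label{basic}
|\nu(f)|\le CL_0\int(\Delta f)^*dA,\qquad
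\Bigl|\iint k\,d\nu\,d\nu\Bigr|\le CL_0^2\iint(\Delta_z\Delta_wk)^*dA\,dA.
\end{equation}
Taking for $f$ a bump function, we also get
\begin{equation}\label{count}
|\nu|(B(y,1))\le CL_0.
\end{equation}
Fix a smooth radial cutoff $\omega$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Write $\omega^{(s)}(z,w)=\omega((z-w)/s)$.

\begin{lemma}\label{lem-kernel}
Let $1\le s\le d\le r$. Let $k$ be supported in $B(x,r)^2$ and smooth off the diagonal, with
$$
|\partial^\alpha k(z,w)|\le(|z-w|^{-1}+d^{-1})^{|\alpha|},\qquad0\le|\alpha|\le4.
$$
Then
\begin{align*}
\Bigl|\iint k\,(1-\omega^{(s)})\,d\nu\,d\nu\Bigr|&\le CL_0^2\bigl(r^2/s^2+r^4/d^4\bigr),\\
\Bigl|\iint'k\,d\nu\,d\nu\Bigr|&\le CL_0^2\bigl(r^2+r^4/d^4\bigr).
\end{align*}
\end{lemma}

\begin{proof}
The fourth derivatives of $k(1-\omega^{(s)})$ are bounded by $C(s+|z-w|)^{-4}+Cd^{-4}$. So \eqref{basic} gives the first bound. For the second, take $s=1$ and bound the integral of $k\omega^{(1)}$ by \eqref{count}.
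\end{proof}

We also need a local expression for the energy. Given $B(x,r)$ with $r\ge\rho$, let $\eta$ be a smooth cutoff at scale $r$, equal to $1$ on $B(x,2r)$ and supported in $B(x,3r)$. Put
$$
\mu=\eta\nu,\qquad\Phi=U-\log|\cdot|*\mu .
$$
For $z\in B(x,3r/2)$, Green's formula shows that $\Phi(z)$ equals a constant minus
$$
\frac1{2\pi}\int U(w)\Bigl(2\nabla\eta(w)\cdot\nabla_w\log|z-w|+\Delta\eta(w)\log\frac{|z-w|}r\Bigr)dA(w).
$$
The integrand is supported where $|w-x|\ge2r$. Therefore
\begin{equation}\label{harm}
|\partial^\alpha\Phi|\le CL_0r^{-|\alpha|}\quad\text{on }B(x,r),\qquad1\le|\alpha|\le3.
\end{equation}
From now on, fix a disc $D\supset B(0,6R^2)$ for which Proposition \ref{prop-G}(2) holds. When particles move within $B(x,r)$ and all others stay fixed, $\Phi$ is unchanged up to an additive constant, and
\begin{equation}\label{local-H}
H=-\frac12\iint'\log|z-w|\,d\mu\,d\mu-\sum_{z_i\in B(x,r)}\Phi(z_i)+\mathrm{const}.
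\end{equation}

\subsection{Sliding particles along ellipses}
For $a\in\{1,i\}$, put
$$
s_a(z)=\re(a\bar z/z),\qquad\Lambda z=2iz+a\bar z,\qquad M_t=\exp(t\Lambda).
$$
The real-linear map $\Lambda$ has trace zero and $\Lambda^2=-3$. So $M_t$ preserves area, and it also preserves the quadratic form
$$
\|z\|^2=\im(\bar z\,\Lambda z)=2|z|^2+\im(a\bar z^2),\qquad|z|^2\le\|z\|^2\le3|z|^2.
$$
For $|t|\le1$ we have
\begin{equation}\label{strain}
\log(|M_tz|/|z|)=t\,s_a(z)+t^2s_{a,t}(z),
\end{equation}
where $s_{a,t}$ is homogeneous of degree zero and smooth on the unit circle, uniformly in $t$.

Fix a smooth nondecreasing function $\psi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$
\chi_{y,a}(z)=\psi\Bigl(\frac{\rho-\|z-y\|}b\Bigr),\qquad
T_{y,a}=\iint'\chi_{y,a}(z)\chi_{y,a}(w)s_a(z-w)\,d\nu\,d\nu .
$$

\begin{lemma}\label{lem-slide}
There is a random variable $L\ge L_0$, with $\ee L^k\le C(k)\tau^k$ for all $k\ge1$, such that
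$$
|T_{y,a}|\le CL^3\rho^{9/5}\qquad\text{for all }y\in\ZZ^2\cap B(0,3R^2),\ a\in\{1,i\}.
$$
\end{lemma}

\begin{proof}
Fix $y$, $a$ and a sign. Take $y$ as the origin of coordinates and write $\chi=\chi_{y,a}$. Choose $t$ uniformly in $\pm[t_0,2t_0]$. Then, independently for each particle $z$, move it to $M_tz$ with probability $\chi(z)$. Let $H'$ be the new energy, and put
$$
E^\pm_{y,a}=\ee[H'-H\mid G].
$$
Since $\chi\circ M_t=\chi$ and $\det M_t=1$, the one-particle Markov kernel preserves area. The whole move therefore preserves Lebesgue measure on $D^n$. By Proposition \ref{prop-G}(2), $\ee e^{-\beta(H'-H)}=1$. Jensen's inequality gives $\ee\exp(-\beta E^\pm_{y,a})\le1$. There are $O(R^4)$ choices of $(y,a,\pm)$, so
$$
L=L_0+\max_{y,a,\pm}(-E^\pm_{y,a})^+
$$
has the required moments. We shall prove the deterministic bound
\begin{equation}\label{energy-change}
E^\pm_{y,a}\le\mp\tfrac34t_0T_{y,a}+CL_0^3\rho^{8/5}.
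\end{equation}
As $E^\pm_{y,a}\ge-L$ and $t_0=\rho^{-1/5}$, this implies the lemma.

Use \eqref{local-H} with $r=\rho$. Distinct particles move independently, and the continuous part of $\mu$ is invariant under the one-particle kernel. Hence, for almost every $t$, the conditional mean of $H'-H$ given $G$ and $t$ is $I_1+I_2+I_3$, where
\begin{align*}
I_1&=-\frac12\iint'\chi(z)\chi(w)\log\frac{|M_t(z-w)|}{|z-w|}\,d\nu(z)\,d\nu(w),\\
I_2&=-\iint'\chi(z)(1-\chi(w))\eta(w)\log\frac{|M_tz-w|}{|z-w|}\,d\nu(z)\,d\nu(w),\\
I_3&=-\nu\bigl(\chi\cdot(\Phi\circ M_t-\Phi)\bigr).
\end{align*}
Note that $t_0^2\rho^2=\rho b=\rho^4/b^4=\rho^{8/5}$. By \eqref{strain} and Lemma \ref{lem-kernel} with $d=b$,
$$
I_1=-\tfrac12tT_{y,a}+O(L_0^2\rho^{8/5}).
$$
By \eqref{basic} and \eqref{harm}, $|I_3|\le CL_0^2\rho^2/b^2$.

To estimate $I_2$, introduce the layer $\Sigma=\{\rho-3b\le\|z\|\le\rho\}$, of area $O(\rho b)$. If $\chi(z)(1-\chi(w))\ne0$ and $|M_tz-w|\le b$, then $z\in\Sigma$. This holds also for $t=0$. Write $\log|\cdot|=\lambda-e$. The function $e$ is supported in $B(0,1)$, and $0\le e\le C+\log^+(1/|\cdot|)$.

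The fourth derivatives of $\chi(z)(1-\chi(w))\eta(w)\lambda(M_tz-w)$ are bounded by
$$
C\jb{M_tz-w}^{-4}+Cb^{-4}\log\rho .
$$
Apply \eqref{basic} at $t$ and at $0$, treating the regions $|M_tz-w|\le b$ and $|M_tz-w|>b$ separately. The contribution of $\lambda$ to $I_2$ is at most
$$
CL_0^2\bigl(\rho b+\rho^2/b^2+\rho^4b^{-4}\log\rho\bigr).
$$

The contribution of $e$ to $I_2$ is
$$
\iint'\chi(z)(1-\chi(w))\bigl(e(M_tz-w)-e(z-w)\bigr)\,d\nu\,d\nu .
$$
In the term with $-e(z-w)$, pairs of particles contribute a nonpositive amount. The rest of that term is $O(L_0\rho b)$, since $e$ is integrable. In the other term, use
$$
e\le C\log\rho\cdot\mathbb I_{B(0,1)}+\log^+(\rho^{-5}/|\cdot|).
$$
By \eqref{count}, the first summand contributes $O(L_0^2\rho b\log\rho)$. For $z\in\Sigma$ and $|t|,|t'|\le2t_0$ we have $|M_tz-M_{t'}z|\ge c\rho|t-t'|$. So for every $w$, the mean over $t$ of $\log^+(\rho^{-5}/|M_tz-w|)$ is at most $C\rho^{-6}/t_0\le C\rho^{-5}$. The relevant pairs $(z,w)$ have $|\nu|\otimes|\nu|$-measure $O(L_0^2\rho^4)$, so the second summand contributes $O(L_0^2)$ on average.

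Since $\log\rho\le L_0$ and the mean of $t$ is $\pm\frac32t_0$, we obtain \eqref{energy-change}.
\end{proof}

\subsection{The anisotropy at large scales}
Define signed measures $\theta_a$ by
$$
\theta_a(f)=\iint'f(z)\,s_a(z-w)\,\omega^{(\ell)}(z,w)\,d\nu\,d\nu .
$$
By \eqref{count}, $|\theta_a|(B(y,1))\le CL^2\ell^2$ for $|y|\le3R^2$.

\begin{lemma}\label{lem-stress}
Let $|x|\le4R$ and $r_0\le r\le R^2$. If $f$ is supported in $B(x,r)$, $|f|\le r^{-2}$ and $|\nabla f|\le r^{-3}$, then $|\theta_a(f)|\le CL^3\rho^{-1/5}$.
\end{lemma}

\begin{proof}
Split $T_{y,a}$ using $\omega^{(\ell)}$. Bound the far part by Lemma \ref{lem-kernel}. In the near part, replace $\chi_{y,a}(w)$ by $\chi_{y,a}(z)$; the pointwise error is $O(\ell/b)$. This gives
$$
|T_{y,a}-\theta_a(\chi_{y,a}^2)|\le CL^2\bigl(\rho^2/\ell^2+\rho^4/b^4+\rho^2\ell^3/b\bigr)\le CL^2\rho^{9/5}.
$$
Moving $y\in B(0,2R^2)$ to the nearest lattice point changes $\theta_a(\chi_{y,a}^2)$ by $O(L^2\ell^2\rho^2/b)$. By Lemma \ref{lem-slide}, therefore, $|\theta_a(\chi_{y,a}^2)|\le CL^3\rho^{9/5}$ for all $y\in B(0,2R^2)$. Put
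$$
\tilde f(z)=\int f(y)\chi_{y,a}(z)^2dA(y)\Big/\int\chi_{0,a}^2\,dA .
$$
The denominator is of order $\rho^2$ and $\int|f|\,dA\le\pi$, so $|\theta_a(\tilde f)|\le CL^3\rho^{-1/5}$. The function $f-\tilde f$ is supported in $B(x,2r)$ and bounded by $\rho r^{-3}$. Hence $|\theta_a(f-\tilde f)|\le CL^2\ell^2\rho/r\le CL^2\rho^{-4/5}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-ward}}
Let $\xi$ be admissible of scale $r$ and supported in $B(x,r)$. Regard $v=\nabla\xi$ as a complex-valued function, and put $D_v=\sum_iv(z_i)\cdot\nabla_{z_i}$. By \eqref{local-H},
$$
D_vH=-\iint'\re\frac{v(z)}{z-w}\,dX(z)\,d\mu(w)-X(v\cdot\nabla\Phi).
$$
Substitute $X=\nu+dA/\pi$. The area measure contributes $-\pi^{-1}\int\nabla\xi\cdot\nabla U\,dA=2\nu(\xi)$. Symmetrizing the rest, we get $D_vH=2\nu(\xi)-\mathcal A$, where
$$
\mathcal A=\frac12\iint'\re\frac{v(z)-v(w)}{z-w}\,\eta(z)\eta(w)\,d\nu\,d\nu+\nu(v\cdot\nabla\Phi).
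$$
Since $\beta>0$, the conditional density $e^{-\beta H}$ lies in the Sobolev space $W^{1,1}(D^n)$. The field $v$ vanishes near $\partial D$. Conditional integration by parts therefore gives
$$
\ee[D_vF(Y)]=\ee\bigl[F(Y)(\beta D_vH-X(\Delta\xi))\bigr].
$$
All terms are integrable, by \eqref{osc-moment} and the bound on $\mathcal A$ proved below. As $D_v\nu(\xi_l)=X(\nabla\xi\cdot\nabla\xi_l)$ and $X(\Delta\xi)=\nu(\Delta\xi)$, this is \eqref{ward} with
$$
\mathcal E(\xi)=\mathcal A/2+\nu(\Delta\xi)/2\beta .
$$

By \eqref{basic} and \eqref{harm}, both $\nu(\Delta\xi)$ and $\nu(v\cdot\nabla\Phi)$ are $O(L^2r^{-2})$. It remains to bound the double integral in $\mathcal A$. We have
$$
\frac{v(z)-v(w)}{z-w}=\int_0^1\Bigl(\partial v+\frac{\bar z-\bar w}{z-w}\,\bar\partial v\Bigr)(w+s(z-w))\,ds .
$$
So the kernel, multiplied by $cr^2$, satisfies the assumptions of Lemma \ref{lem-kernel} on $B(x,3r)$ with $d=r$. Its part with the factor $1-\omega^{(\ell)}$ thus contributes $O(L^2\ell^{-2})$.

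On the support of $\omega^{(\ell)}$, the kernel vanishes unless $z\in B(x,2r)$, and it equals
$$
\tfrac12\Delta\xi(z)+\re\bar\partial v(z)\,s_1(z-w)+\im\bar\partial v(z)\,s_i(z-w)+O(\ell r^{-3}).
$$
By \eqref{count}, the remainder contributes $O(L^2\ell^3/r)$. By Lemma \ref{lem-stress}, the two middle terms contribute $O(L^3\rho^{-1/5})$. For the first term, restore the diagonal and use \eqref{basic}:
$$
\iint'\Delta\xi(z)\,\omega^{(\ell)}d\nu\,d\nu=\iint\Delta\xi(z)\,\omega^{(\ell)}d\nu\,d\nu-\nu(\Delta\xi)=O(L^2\ell^{-2}).
$$
Since $\ell^{-2}=\rho^{-1/5}$ and $r\ge\rho^2$, we conclude that $|\mathcal E(\xi)|\le CL^3\rho^{-1/5}$. \qed

\section{Conclusion of the proof of Theorem \ref{mainthm}}\label{sec-concl}

\subsection{Comparison with the Gaussian free field}
Let $\Gamma$ be the Gaussian free field on $\CC$, defined modulo constants and normalized by
$$
\Var\Gamma(f)=-\frac1\beta\iint\log|z-w|f(z)f(w)\,dA\,dA,\qquad\int f\,dA=0 .
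$$
Thus $\Var\Gamma(\Delta\xi/2\pi)=(2\pi\beta)^{-1}\int|\nabla\xi|^2dA$. The law of $\Gamma$ is invariant under dilations. Covariances of differences of the averages $\Gamma_r(x)$ are computed from
\begin{equation}\label{cov}
\iint\log|z-w|\,\varphi_r(z-x)\varphi_{r'}(w-x')\,dA\,dA=\log\max(r,r',|x-x'|)+O(1).
\end{equation}
For a smooth function $F$ on $\mathbb R^n$, put
$$
\|F\|=\sup\sum_k|\partial_kF|+\sup\sum_{k,l}|\partial_k\partial_lF| .
$$

\begin{proposition}\label{prop-compare}
Let $Y$ be a random vector, each coordinate of which has the form $U_r(x)-U_{r'}(x')$ with $r,r'\in[r_0,R]$ and $x,x'\in B(0,4R)$. Let $\widehat Y$ be the same vector with $\Gamma$ in place of $U$. Then
$$
|\ee F(Y)-\ee F(\widehat Y)|\le C\tau^{-2}\|F\|,
$$
where $C$ does not depend on the number of coordinates.
\end{proposition}

\begin{proof}
On $B(0,4R)$ we have $|\nabla U_{R^2}|\le CLR^{-2}$, so the oscillation of $U_{R^2}$ there is at most $CL/R$. By scaling, the oscillation of $\Gamma_{R^2}$ there has mean at most $C/R$. We may therefore replace each $U_r$ by $U_r-U_{R^2}$, and each $\Gamma_r$ by $\Gamma_r-\Gamma_{R^2}$.

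For $r_0\le s\le s'\le\min(2s,R^2)$ we have $U_s(x)-U_{s'}(x)=\nu(\xi)$, where
$$
\xi(z)=\lambda\Bigl(\frac{z-x}s\Bigr)-\lambda\Bigl(\frac{z-x}{s'}\Bigr)+\log\frac s{s'} .
$$
This $\xi$ is a bounded multiple of an admissible function of scale $s'$. So now $Y_k=\nu(\xi_k)$, where $\xi_k$ is a sum of $O(\tau)$ admissible functions, and $\widehat Y$ has covariance
$$
C_{kl}=\frac1{2\pi\beta}\int\nabla\xi_k\cdot\nabla\xi_l\,dA .
$$
By \eqref{basic}, $|\nu(\nabla\xi\cdot\nabla\xi')|\le CLr_0^{-2}$ for admissible $\xi,\xi'$. Summing \eqref{ward}, we obtain, for bounded $C^1$ functions $f$ with bounded gradient,
\begin{equation}\label{stein}
\ee[Y_kf(Y)]=\sum_l\ee[(C_{kl}+\mathcal E_{kl})\partial_lf(Y)]+\ee[\mathcal E_kf(Y)].
\end{equation}
Here all $|\mathcal E_k|$ and $|\mathcal E_{kl}|$ are bounded by the single random variable $C\tau L^3\rho^{-1/5}$, whose mean is $O(\tau^{-2})$.

Let $F^{(s)}(y)=\ee F(e^{-s}y+\sqrt{1-e^{-2s}}\,\widehat Y)$. Then $\|F^{(s)}\|\le e^{-s}\|F\|$ and
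$$
\partial_sF^{(s)}=\sum_{k,l}C_{kl}\partial_k\partial_lF^{(s)}-\sum_ky_k\partial_kF^{(s)} .
$$
Apply \eqref{stein} to $f=\partial_kF^{(s)}$ and sum over $k$. This gives
$$
\Bigl|\frac d{ds}\ee F^{(s)}(Y)\Bigr|\le C\tau^{-2}e^{-s}\|F\| .
$$
Integrating over $0<s<\infty$ completes the proof.
\end{proof}

We apply this to the smoothed maxima
$$
F_q(y)=\frac1q\log\sum_kw_ke^{qy_k},\qquad q>0,\ w_k>0 .
$$
The weights are equal to $1$ unless stated otherwise. We have $\sum|\partial_kF_q|=1$ and $\sum|\partial_k\partial_lF_q|\le2q$. Taking $F=\psi(F_q-s)$ gives, for every real $s$,
\begin{equation}\label{transfer}
\Prob(F_q(Y)>s+1)\le\Prob(F_q(\widehat Y)>s)+C(1+q)\tau^{-2}.
\end{equation}
The same holds with $Y$ and $\widehat Y$ interchanged.

\subsection{The upper bound}
Write
$$
I(R)=\log\|e^U\|_{L_p(B(0,R))},\qquad\kappa=\kappa(p),\qquad Y_x=U_{r_0}(x)-U_R(0).
$$

\begin{lemma}\label{lem-upper}
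Almost surely, $\limsup_{R\to\infty}I(R)/\log R\le\kappa$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. Let $\mathcal N=r_0\ZZ^2\cap B(0,2R)$, $Y=(Y_x)_{x\in\mathcal N}$ and $q=\min(p,2\sqrt\beta)$. Then $q\kappa=2+q^2/2\beta$.

Apply \eqref{osc-moment} with $s=4/\eps$. For large $R$, outside an event of probability $1/R$, we have $\Omega(x,2r_0)\le\eps\tau$ for all $x\in\mathcal N$. In that case $|U_{r_0}(0)|\le C\eps\tau$, and by \eqref{submean} we have $U\le U_{r_0}(x)+C\eps\tau$ on each $B(x,r_0)$. The $\ell_p$-norm is at most the $\ell_q$-norm, so
$$
I(R)\le F_q(Y)+\bigl(U_R(0)-U_{r_0}(0)\bigr)+C\eps\tau+C\log r_0 .
$$
By \eqref{cov}, the variances of $\widehat Y_x$ and of $\Gamma_R(0)-\Gamma_{r_0}(0)$ are at most $\tau/\beta+C$. Hence $\ee e^{qF_q(\widehat Y)}\le CR^{q\kappa}$. Each of the events
$$
\{F_q(\widehat Y)>(\kappa+\eps)\tau\},\qquad\{\Gamma_R(0)-\Gamma_{r_0}(0)>\eps\tau\}
$$
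therefore has probability at most a negative power of $R$. Apply \eqref{transfer} to both, the second with a single coordinate. For large $R$,
$$
\Prob\bigl(I(R)>(\kappa+C\eps)\tau\bigr)\le C\tau^{-2}.
$$
This is summable along $R=e^n$. Since $I$ is nondecreasing and $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The lower bound}
We use two known results on Gaussian fields.

\begin{enumerate}
\item[(G1)] (Ding--Roy--Zeitouni \cite[Theorem 1.2]{DRZ}.) Suppose that centred Gaussian fields on $\{0,\dots,n-1\}^2$ have covariance $\log n-\log^+|u-v|+O(1)$, uniformly in $n,u,v$. Then their maxima, minus $2\log n-\frac34\log\log n$, form a tight sequence.
\item[(G2)] (Kahane \cite{Ka}; see \cite{Ber, RV}.) Let $h$ be a centred Gaussian field on a neighbourhood of $B(0,1)$ whose covariance is $-\log|x-y|$ plus a smooth function, and let $0<\gamma<2$. Then, as $\eps\to0$,
$$
\int_{B(0,1)}\exp\Bigl(\gamma h_\eps-\frac{\gamma^2}2\Var h_\eps\Bigr)dA
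$$
converges in probability to an almost surely positive random variable.
\end{enumerate}

\begin{lemma}\label{lem-lower}
As $R\to\infty$, we have $\Prob\bigl(I(2R)\ge U_R(0)+\kappa\tau-\tau^{1/4}\bigr)\to1$.
\end{lemma}

\begin{proof}
For finite $p$, Jensen's inequality gives
\begin{equation}\label{jensen}
e^{pU_{r_0}}\le e^{pU}*\varphi_{r_0}.
\end{equation}

First let $p\ge2\sqrt\beta$, so that $\kappa=2/\sqrt\beta$. Let $x$ run over $r_0\{0,\dots,n-1\}^2$, where $n=\lfloor R/r_0\rfloor$. By \eqref{jensen}, or trivially if $p=\infty$,
$$
I(2R)\ge U_R(0)+\max_xY_x-C .
$$
By \eqref{cov}, the field $\sqrt\beta\,\widehat Y$ satisfies the assumption of (G1). So $\max_x\widehat Y_x\ge\kappa\tau-C\log\tau$ with probability tending to one. For $q=\tau$, the function $F_q$ differs from the maximum by at most $2$, and the error in \eqref{transfer} is $O(1/\tau)$. Hence the same lower bound, with a larger $C$, holds for $\max_xY_x$.

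Now let $p<2\sqrt\beta$. By \eqref{jensen},
$$
I(2R)\ge U_R(0)+\frac1p\log\int_{B(0,R)}e^{pY_x}dA(x).
$$
The bound \eqref{transfer} is uniform in the weights and in the number of coordinates. Passing to the limit in Riemann sums, we may apply it to the last term, with $s+2$ in place of $s+1$. It thus suffices to bound the corresponding Gaussian integral from below.

Put $h=\sqrt\beta(\Gamma-\Gamma_1(0))$, $\gamma=p/\sqrt\beta<2$ and $\eps=r_0/R$. The covariance of $h$ is $-\log|x-y|+\lambda(x)+\lambda(y)+\mathrm{const}$, and $\Var h_\eps=\log(1/\eps)+O(1)$ on $B(0,1)$. By scaling, $\int_{B(0,R)}e^{p\widehat Y_x}dA$ has the law of $R^2\int_{B(0,1)}e^{\gamma h_\eps}dA$. By (G2), with probability tending to one, its logarithm is at least
$$
(2+\gamma^2/2)\tau-C\log\tau=p\kappa\tau-C\log\tau .\qedhere
$$
\end{proof}

\subsection{Conclusion of the proof of Lemma \ref{main-lemma}}
If $a>\kappa$, then Lemma \ref{lem-upper} and summation over dyadic annuli give $\jb z^{-a}e^U\in L_p$.

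If $\jb z^{-a}e^U\in L_p$ for some $a\le\kappa$, then
$$
J=\sup_{r\ge1}\bigl(I(2r)-\kappa\log r\bigr)
$$
is finite. It remains to show that $J=\infty$ almost surely.

Fix an integer $m$, and put $R_j=R^{j/m}$ for $j=1,\dots,m$. By \eqref{osc-moment}, $U_{r_0}(0)/\sqrt\tau\to0$ in probability. Proposition \ref{prop-compare} and \eqref{cov}, applied to the differences $U_{R_j}(0)-U_{r_0}(0)$, then give the convergence in law
$$
\sqrt{\beta/\tau}\,\bigl(U_{R_j}(0)\bigr)_{j\le m}\longrightarrow(\mathcal B_{j/m})_{j\le m},
$$
where $\mathcal B$ is a standard Brownian motion. Apply Lemma \ref{lem-lower} at each of the radii $R_j$. With probability tending to one,
$$
J\ge\max_{j\le m}U_{R_j}(0)-\tau^{1/4}.
$$
The random variable $J$ does not depend on $R$. Letting $R\to\infty$, we obtain
$$
\Prob(J=\infty)\ge\Prob\Bigl(\max_{j\le m}\mathcal B_{j/m}>0\Bigr).
$$
The right-hand side tends to one as $m\to\infty$. This proves Lemma \ref{main-lemma}, and with it Theorem \ref{mainthm}. \qed

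\begin{thebibliography}{99}

\bibitem{Am} Y. Ameur, \emph{Repulsion in low temperature $\beta$-ensembles}, Comm. Math. Phys. 359 (2018).

\bibitem{AHM} Y. Ameur, H. Hedenmalm, N. Makarov, \emph{Random normal matrices and Ward identities}, Ann. Probab. 43 (2015).

\bibitem{AR} Y. Ameur, J. L. Romero, \emph{The planar low temperature Coulomb gas: separation and equidistribution}, arXiv:2010.10179.

\bibitem{AS} S. Armstrong, S. Serfaty, \emph{Local laws and rigidity for Coulomb gases at any temperature}, Ann. Probab. 49 (2021).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, \emph{The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem{Ber} N. Berestycki, \emph{An elementary approach to Gaussian multiplicative chaos}, Electron. Commun. Probab. 22 (2017).

\bibitem{BS} A. Borichev, M. Sodin, \emph{The Bargmann--Fock excess for the randomly perturbed lattice}, arXiv:2612.20299.

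\bibitem{BSZ} P. Bourgade, M. Sodin, O. Zeitouni, \emph{The Paley--Wiener excess and a local law for the $\mathrm{Sine}_\beta$ process}, arXiv:2611.12602.

\bibitem{Buf} A. I. Bufetov, \emph{The sine-process has excess one}, arXiv:1912.13454.

\bibitem{Ch} S. Chatterjee, \emph{An error bound in the Sudakov--Fernique inequality}, arXiv:math/0510424.

\bibitem{DRZ} J. Ding, R. Roy, O. Zeitouni, \emph{Convergence of the centered maximum of log-correlated Gaussian fields}, Ann. Probab. 45 (2017); arXiv:1503.04588.

\bibitem{Gh} S. Ghosh, \emph{Determinantal processes and completeness of random exponentials: the critical case}, Probab. Theory Related Fields 163 (2015).

\bibitem{HM} H. Hedenmalm, N. Makarov, \emph{Coulomb gas ensembles and Laplacian growth}, Proc. Lond. Math. Soc. 106 (2013).

\bibitem{Joh} K. Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J. 91 (1998).

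\bibitem{Ka} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).

\bibitem{LLZ} G. Lambert, T. Lebl\'e, O. Zeitouni, \emph{Law of large numbers for the maximum of the two-dimensional Coulomb gas potential}, arXiv:2303.09912.

\bibitem{LLW} G. Lambert, M. Ledoux, C. Webb, \emph{Quantitative normal approximation of linear statistics of $\beta$-ensembles}, Ann. Probab. 47 (2019).

\bibitem{Leb} T. Lebl\'e, \emph{DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP}, arXiv:2410.04958.

\bibitem{LS} T. Lebl\'e, S. Serfaty, \emph{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. 28 (2018).

\bibitem{Pei} L. Peilen, \emph{On the maximum of the potential of a general two-dimensional Coulomb gas}, arXiv:2403.00670.

\bibitem{Per} A. M. Perelomov, \emph{On the completeness of a system of coherent states}, Theoret. and Math. Phys. 6 (1971).

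\bibitem{RV} R. Rhodes, V. Vargas, \emph{Gaussian multiplicative chaos and applications: a review}, Probab. Surv. 11 (2014).

\bibitem{ST} E. B. Saff, V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Th} E. Thoma, \emph{A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits}, arXiv:2501.02733.

\end{thebibliography}
\end{document}
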